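# Equilibria of every volume and the global Bohr–Wheeler branch in the liquid drop model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frank constructed non-spherical critical points of the liquid drop energy with volumes close to 10. We prove that for every volume there are infinitely many non-congruent critical points, each bounded by a smooth embedded sphere. We also continue the prolate half of Frank's branch globally. It stays embedded, never returns to a ball, and develops a neck that pinches off. If the volume is bounded along the branch, then it tends to zero and the rescaled drops converge to a chain of touching equal balls.

## 1. Introduction

The liquid drop energy of $\Omega\subset\mathbb R^3$ is $\operatorname{Per}\Omega+D(\Omega)$, where
$$D(\Omega)=\frac12\int_\Omega U,\qquad U(x)=\int_\Omega\frac{dy}{|x-y|}.$$
Its volume-constrained critical points satisfy
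$$H+U=\mu\quad\text{on }\partial\Omega,\tag{1}$$
where $H$ is the sum of the principal curvatures and $\mu$ is a constant. An *equilibrium* is a bounded connected open set with $C^2$ boundary satisfying (1). Its boundary is $C^\infty$ by the usual elliptic bootstrap.

### Previous results

Balls are equilibria. Chodosh and Gianocca [CG] proved that they are the only minimizers up to volume $3.512\ldots$, and that there is no minimizer for larger volume. The known non-spherical equilibria are the following.

* Frank [F] constructed a local branch bifurcating from the ball of volume $V=10$. De Regibus, Grossi and Musso [DGM] constructed local branches at each $V=(n+2)(2n+1)/2$, $n\ge2$.
* For sufficiently large $V$ there are the tori of Ren and Wei [RW] and the closed necklaces of del Pino, Musso and Zúñiga [PMZ], extended in [APM].
* For sufficiently small $V$, del Pino, Frank and Musso [PFM] constructed an equilibrium close to two touching balls.

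To my knowledge, no non-spherical equilibrium has been established outside these ranges, and infinitely many were not known at any volume. (I recall that an early version of [CM] announced min-max critical points for $3.512<V<10$. Its current title refers to the area functional.)

Bohr and Wheeler [BW] predicted that the branch from $V=10$ continues to $V=0$ and ends in two touching balls. Numerical work supports this [CS, XD]. It is stated as an open problem in [F] and [PFM], and I know of no global result on this branch.

### New results

Write $r=(x_1^2+x_2^2)^{1/2}$ and $z=x_3$. A *drop* is a set
$$\Omega=\{r<f(z),\ |z|<L\},$$
where $f$ is even, continuous, positive on $(-L,L)$ and zero at $\pm L$. A *neck* is a local minimum of $f$ in $(-L,L)$. Let $a(\Omega)$ be the infimum of $f$ over all necks, with $a=\infty$ if there is none.

A drop of volume $V$ is an *$(N,\varepsilon)$-chain* if:

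* $f$ has exactly $2N-1$ critical points, all nondegenerate;
* each of the $N$ pieces into which the necks cut $\partial\Omega$ is within Hausdorff distance $\varepsilon\ell$ of a sphere of radius $\ell=(3V/(4\pi N))^{1/3}$.

**Theorem 1.** There are absolute constants $\delta_0,C>0$ with the following property. If $N\ge2$, $V>0$ and
$$\delta:=\frac{V\log N}{N}\le\delta_0,$$
then there is an equilibrium of volume $V$ that is an $(N,C\sqrt\delta)$-chain. In particular, **for every $V>0$ there are infinitely many pairwise non-congruent equilibria of volume $V$**, each bounded by a smooth embedded sphere.

**Theorem 2.** The prolate half of Frank's branch extends to a curve $(\Omega_s)_{s\ge0}$ of equilibrium drops, where $\Omega_0$ is the ball of volume 10. The map $s\mapsto(L_s,f_s^2(L_s\,\cdot))\in\mathbb R\times C^2[-1,1]$ is continuous and locally has a real-analytic reparametrization. Moreover:

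1. For every $s>0$, $\Omega_s$ is a union of balls centred on the axis, and the two poles are its only umbilic points. In particular it is not a ball.
2. For all large $s$ the drop has a neck, and $a(\Omega_s)/|\Omega_s|^{1/3}\to0$ as $s\to\infty$.
3. Either $\sup_s|\Omega_s|=\infty$, or $|\Omega_s|\to0$ and there is a fixed $N\ge2$ such that $\Omega_s$ is an $(N,o(1))$-chain as $s\to\infty$.

Theorem 2 does not prove the whole Bohr–Wheeler prediction: I do not exclude unbounded volume, and I do not prove that $N=2$.

The proof of Theorem 1 is a Schauder fixed point argument in a phase variable that resolves all necks at once, with estimates uniform in $N$. It uses the classical flux of Delaunay surfaces (see [KKS]). The balance between this flux and the Coulomb force also underlies [PFM]. Shapes with several necks were computed numerically in [SLP].

The proof of Theorem 2 rewrites (1) as a fixed point equation, with a positive kernel, for the difference of the principal curvatures. This allows the use of Dancer's global bifurcation theory in cones [D, BT].

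Below, $C$ denotes positive constants, which are absolute unless stated otherwise.

## 2. Identities for drops

We also consider the equation
$$H+\lambda U=\text{const}\quad\text{on }\partial\Omega.\tag{$1_\lambda$}$$
If $\Omega$ solves it with $\lambda>0$, then $\lambda^{1/3}\Omega$ is an equilibrium.

### The force across a section

Let $\Omega$ be a drop whose meridian has a Lipschitz parametrization. Let $W$ be the restriction of $U$ to the meridian, and put
$$I(z)=\int r^2\,dW,\qquad F(z)=\iint_{\substack{x,y\in\Omega\\ x_3>z>y_3}}\frac{x_3-y_3}{|x-y|^3}\,dx\,dy .$$
The first integral runs along the meridian from the north pole down to height $z$.

**Lemma 3.** If $f\le R$, then
$$|\nabla U|\le CR,\qquad U\le CR^2\log(2+|\Omega|/R^3),\tag{2}$$
$$0\le F\le\pi R^2\sup U,\qquad |\pi I-F|\le CRf^3.\tag{3}$$

*Proof.* Integrating $|x-y|^{-2}$ over the infinite cylinder of radius $R$ gives the gradient bound. For $h\ge2R$, the region $|y_3-x_3|<h$ contributes at most $CR^2\log(h/R)$ to $U(x)$, and the rest contributes at most $|\Omega|/h$. Taking $h=R(2+|\Omega|/R^3)$ proves (2).

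In the definition of $F$, let $x$ range over the whole half-cylinder $\{r<R,\ x_3>z\}$ and integrate in $x_3$. This gives $F\le\pi R^2\sup U$.

Let $D_z$ be the section of $\Omega$ at height $z$. By antisymmetry of the kernel, Green's theorem in the meridian plane and an integration by parts,
$$F(z)=-\int_{\Omega\cap\{x_3>z\}}\partial_3U=\int_{D_z}U-\pi\int W\,d(r^2)=\pi I(z)+\int_{D_z}(U-W(z)).$$
The last term is $O(Rf^3)$ by (2). ∎

### Curvature and flux

Let $\tau$ be arclength from the north pole, and define $\theta$ by $r_\tau=\cos\theta$, $z_\tau=-\sin\theta$. The principal curvatures are $k=\theta_\tau$ and $m=\sin\theta/r$. The *flux* is
$$P=r^2(m-k)=2r\sin\theta-r^2H.$$
Since $PH=r^2(m^2-k^2)$,
$$\cos^2\theta+(rk)^2=1-PH.\tag{4}$$

Call a drop *regular* if $u=f^2\in C^2[-L,L]$ and $u'(L)<0$. Its boundary is then $C^2$. Put
$$c=z+\tfrac12u',\qquad \rho=(u+\tfrac14u'^2)^{1/2}>0.$$
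The outer normal at a boundary point $y$ of height $z$ is $\nu=(y-c(z)e_3)/\rho(z)$. Direct calculation gives
$$m=\frac1\rho,\qquad m-k=\frac{uc'}{\rho^3},\qquad P=\frac{u^2c'}{\rho^3},\qquad (\rho^2)'=u'c'.\tag{5}$$
Define the positive symmetric kernel
$$K(z,t)=\int_0^{2\pi}\frac{\sin^2\psi\,d\psi}{\big(u(z)+u(t)-2f(z)f(t)\cos\psi+(z-t)^2\big)^{3/2}}.$$

**Lemma 4.** Let $\Omega$ be a regular drop.

(a) It solves $(1_\lambda)$ if and only if $P=\lambda I$.

(b) For $|z|<L$,
$$-W'(z)=\int_{-L}^L(c(z)-c(t))\,u(t)K(z,t)\,dt,\tag{6}$$
$$I(z)=\int_z^L\!\int_{-L}^z(c(t_1)-c(t_2))\,u(t_1)u(t_2)K(t_1,t_2)\,dt_2\,dt_1.\tag{7}$$

(c) If $c'\ge0$, then $\Omega$ is the union of the open balls $B(c(z)e_3,\rho(z))$, $|z|\le L$. Moreover $f\le\rho\le\max f$ and $|\rho'|\le c'$.

*Proof.* (a) We have $P=2u/\rho-uH$, and (5) gives $(2u/\rho)'=u'H$. So $P$ is $C^1$ on $(-L,L)$ if and only if $H$ is, and then $P'=-uH'$. Since $I'=uW'$ and $P(L)=I(L)=0$, the claim follows.

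(b) Fix $x=(f(z),0,z)$ and consider the rotation field $Z(y)=e_2\times(y-c(z)e_3)$. It satisfies
$$Z(x)=-f(z)\,(f'(z),0,1),\qquad \operatorname{div}Z=0,\qquad (Z(x)-Z(y))\cdot(x-y)=0.$$
Hence
$$f(z)W'(z)=-Z(x)\cdot\nabla U(x)=\int_{\partial\Omega}\frac{Z\cdot\nu}{|x-y|}\,dS(y).$$
At a point $y=c(t)e_3+\rho(t)\nu$ of height $t$ and azimuth $\psi$, we have $Z\cdot\nu=(c(t)-c(z))\nu_1$ and $\nu_1\,dS=f(t)\cos\psi\,d\psi\,dt$. Integration by parts gives
$$\int_0^{2\pi}\frac{\cos\psi}{|x-y|}\,d\psi=f(z)f(t)K(z,t).\tag{8}$$
This proves (6). Multiply (6) by $u$ and integrate over $(z,L)$. The contribution of $(z,L)^2$ vanishes by antisymmetry, which leaves (7).

(c) The squared distance from $c(z)e_3$ to the boundary circle at height $t$ is $u(t)+(t-c(z))^2$. Its $t$-derivative is $2(c(t)-c(z))$, so its minimum is $\rho(z)^2$. The centre lies in $\Omega$, because $|c|\le c(L)=L-\rho(L)$. So the ball lies in $\Omega$, and it contains $D_z$. Finally, $\rho'=-c'\cos\theta$ by (5). ∎

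We write $\sin_+\varphi=\max(\sin\varphi,0)$.

**Lemma 5.** Suppose the meridian of a drop with $C^2$ boundary has a Lipschitz parametrization by $\varphi\in[0,(2N-1)\pi]$ such that
$$\cos\theta=A\cos\varphi,\quad rk=A\sin\varphi,\quad |r-\sin_+\varphi|\le\varepsilon,\quad |z_\varphi+\sin_+\varphi|\le\varepsilon,$$
where $A$ is a positive function and $\varepsilon$ is small. Then the drop is an $(N,C\varepsilon)$-chain of volume $N(4\pi/3+O(\varepsilon))$.

*Proof.* The critical points of $f$ are $\varphi=\pi/2+j\pi$, $0\le j\le 2N-2$. There $f''=-k=(-1)^{j+1}A/r\neq0$. Each piece corresponds to a parameter interval of length at most $2\pi$ containing one positive arch of the sine. Integrating $z_\varphi$ over this interval shows that the piece is $C\varepsilon$-close to a unit sphere. The volume is $\pi\int r^2|z_\varphi|\,d\varphi=N(4\pi/3+O(\varepsilon))$, so $\ell=1+O(\varepsilon)$. ∎

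## 3. Proof of Theorem 1

Guided by (4), we treat $P$ and $H$ as unknown functions of the polar angle $\varphi$ of the vector $(\cos\theta,rk)$. In this section a prime means $d/d\varphi$. Put
$$\Phi=(N-\tfrac12)\pi,\qquad \sigma=V/N,\qquad \varepsilon=\sqrt\delta,$$
so that $\sqrt\sigma\le2\varepsilon$. Two absolute constants $\eta,\kappa\in(0,1)$ are fixed in Step 2, and $\delta_0$ is chosen last.

Let $E=\{\varphi\in[\pi/2,\Phi]:\sin\varphi\le\eta\}$. Let $\mathcal K$ be the set of pairs $(P,H)$ of Lipschitz functions on $[0,\Phi]$ with
$$\begin{gathered}|P|\le\varepsilon,\qquad |H-2|\le\varepsilon,\qquad |H'|\le\sqrt\sigma,\\ P(0)=0,\qquad |P'|\le\sqrt\sigma\min(\varphi,1),\qquad P\ge\kappa\sigma\ \text{ on }E.\end{gathered}$$
This set is convex and compact in the uniform norm. It contains $(\kappa\sigma\min(\varphi,1)^2,\,2)$.

**Step 1: a drop for each pair.** For $(P,H)\in\mathcal K$ define
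$$A=\sqrt{1-PH},\qquad S=\sqrt{1-A^2\cos^2\varphi}=\sqrt{\sin^2\varphi+PH\cos^2\varphi},$$
$$r=\frac{S+A\sin\varphi}{H},\qquad J=1-\frac{rH'\cos\varphi}{A},\qquad z(\varphi)=\int_\varphi^\Phi Jr .$$
For small $\delta_0$, both $S$ and $r$ are positive on $(0,\Phi]$:

* On $(0,\pi/2]$ we have $|P|\le\sqrt\sigma\varphi^2/2$, so $S$ and $r$ both equal $(1+O(\varepsilon))\sin\varphi$.
* On $[\pi/2,\Phi]\setminus E$ we have $\sin\varphi>\eta$, so $S\ge\frac12\sin\varphi>0$.
* On $E$ we have $S\ge\max(|\sin\varphi|,\sqrt{\kappa\sigma})$ and $S^2-A^2\sin^2\varphi=PH>0$.

In all three cases $|\sin\varphi|+\sqrt\sigma\min(\varphi,1)\le C_{\eta,\kappa}S$. Also
$$SS'=A^2\sin\varphi\cos\varphi+\tfrac12(PH)'\cos^2\varphi,\qquad |(PH)'|\le C\sqrt\sigma\min(\varphi,1).$$
Thus $S'$ is bounded, and
$$|r'|\le C_{\eta,\kappa}.\tag{9}$$
With constants independent of $\eta$ and $\kappa$, we also have
$$r=\sin_+\varphi+O(\sqrt\varepsilon),\qquad J=1+O(\varepsilon).\tag{10}$$

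The function $z$ is strictly decreasing. Extend the curve to $[0,2\Phi]$ by reflection in $z=0$. Estimate (10) persists, because $\sin(2\Phi-\varphi)=\sin\varphi$. The curve is the meridian of a drop $\Omega\subset\{r<2\}$ with
$$|\Omega|=N\big(4\pi/3+O(\sqrt\varepsilon)\big).$$
Set $\lambda=V/|\Omega|\in[\sigma/5,\sigma/4]$. Using the potential of this drop, define
$$\widetilde H(\varphi)=2-\lambda\big(W(\varphi)-W(0)\big),\qquad \widetilde P(\varphi)=\lambda\int_0^\varphi r^2W'=\lambda I .$$

**Step 2: $(\widetilde P,\widetilde H)\in\mathcal K$.** Let $\varphi\in[\pi/2,\Phi]$. Each of the sets $[\varphi-2\pi,\varphi]\cap[0,2\Phi]$ and $[\varphi,\varphi+2\pi]\cap[0,2\Phi]$ contains an interval of length $\pi/3$ on which the sine is at least $1/2$.

By (10), $\Omega$ therefore contains two cylinders of radius $1/4$ and height $1/8$. They lie on opposite sides of the plane at height $z(\varphi)$, within a bounded distance of it. Hence $F(z(\varphi))\ge F_0$ for an absolute constant $F_0\in(0,1)$.

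On $E$ we have $r\le2\eta$ for small $\delta_0$. By (3) we can fix $\eta$ so small that $\pi I\ge F_0/2$ on $E$. With $\kappa=F_0/(10\pi)$ we get $\widetilde P\ge\kappa\sigma$ on $E$.

Next, (2) gives $U\le C\log N$ and $|\nabla U|\le C$. Together with (3), (9) and (10), this yields
$$|\widetilde P|+|\widetilde H-2|\le C\delta,\qquad |\widetilde H'|\le C\sigma,\qquad |\widetilde P'|\le C\sigma\min(\varphi,1)^2.\tag{11}$$
For small $\delta_0$ these bounds imply the remaining conditions defining $\mathcal K$.

**Step 3: a fixed point.** Suppose $(P_n,H_n)\to(P,H)$ uniformly in $\mathcal K$. Then $r_n\to r$ uniformly and $H_n'\to H'$ weak-$*$ in $L^\infty$, so $z_n\to z$ uniformly. It follows that $|\Omega_n\triangle\Omega|\to0$ and $\lambda_n\to\lambda$. Also $W_n\to W$ uniformly, with bounded Lipschitz constants.

Thus $(\widetilde P_n,\widetilde H_n)\to(\widetilde P,\widetilde H)$ uniformly. Schauder's theorem gives a fixed point, which satisfies
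$$H+\lambda W=\text{const},\qquad P'=-r^2H'\quad\text{a.e.}$$

**Step 4: $H$ is the mean curvature.** Define $\theta$ by $\cos\theta=A\cos\varphi$ and $\sin\theta=S$. The definitions give
$$rH=S+A\sin\varphi,\qquad P=r(S-A\sin\varphi).\tag{12}$$
Hence $2AA'=-(PH)'=H'(r^2H-P)$, that is, $A'=rH'\sin\varphi$. It follows that
$$(A\cos\varphi)'=-JA\sin\varphi,\qquad (A\sin\varphi)'=rH'+JA\cos\varphi .$$
The first identity says $\theta'=JA\sin\varphi/S$. Differentiating the first equation of (12) then gives $r'=Jr\cos\theta/S$. In the variable $d\tau=(Jr/S)\,d\varphi$ we obtain
$$r_\tau=\cos\theta,\qquad z_\tau=-\sin\theta,\qquad \theta_\tau=\frac{A\sin\varphi}{r}=H-\frac{\sin\theta}{r}.$$

The right sides are continuous. So away from the poles and the equator the surface is $C^2$, with mean curvature $H$ and flux $P$. At $\varphi=\Phi$ we have $\theta=\pi/2$, so the reflected surface is $C^2$ across the equator.

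As $\varphi\to0$ we have $\theta\to0$, and $m-k=P/r^2\to0$ by (11). Both principal curvatures therefore tend to $H(0)/2$, and the surface is $C^2$ at the poles.

Thus $\Omega$ solves $(1_\lambda)$, and $\lambda^{1/3}\Omega$ is an equilibrium of volume $V$. By (11), at the fixed point (10) improves to $r=\sin_+\varphi+O(\sqrt\delta)$ and $J=1+O(\delta)$. Lemma 5 shows that the equilibrium is an $(N,C\sqrt\delta)$-chain.

For fixed $V$, every large $N$ is admissible. The diameters are comparable to $N^{2/3}V^{1/3}$, so infinitely many of these equilibria are pairwise non-congruent. ∎

## 4. Global continuation

### The fixed point equation

In this section we normalize $L=1$ and take $\gamma=c'$ as the unknown. Let $X$ be the space of even continuous functions on $[-1,1]$. For $\gamma\in X$ put
$$c(z)=\int_0^z\gamma,\qquad u(z)=2\int_z^1(t-c(t))\,dt,\qquad w=\frac{u}{1-z^2}.$$
The map $\gamma\mapsto w\in C^1[-1,1]$ is affine and continuous. Each $\gamma$ in the open set $\mathcal O=\{\gamma:\min w>0\}$ defines a regular drop, and $\gamma=0$ gives the unit ball.

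For $\gamma\in\mathcal O$ and $h\in X$, let $c_h(z)=\int_0^zh$ and define
$$G_\gamma h(z)=\int_{-1}^1(c_h(z)-c_h(t))\,u(t)K(z,t)\,dt,\qquad T_\gamma h(z)=\frac{\rho(z)^3}{u(z)^2}\int_z^1u\,G_\gamma h .$$
Here $u$, $\rho$ and $K$ are those of $\gamma$. By (5) and Lemma 4, equation $(1_\lambda)$ is equivalent to
$$\mathcal F(\lambda,\gamma):=\gamma-\lambda T_\gamma\gamma=0 .$$

**Lemma 6.**

(a) The map $\gamma\mapsto T_\gamma$ is real-analytic from $\mathcal O$ to the bounded operators on $X$.

(b) For each $j\in\mathbb N$, the set $\{T_\gamma h:\ \|\gamma\|,\|h\|\le j,\ w\ge1/j\}$ is precompact in $X$.

(c) If $\gamma\ge0$ and $w\ge w_0>0$, then $\|T_\gamma\gamma\|\le C(w_0)$.

(d) If $h\ge0$ and $h\not\equiv0$, then $T_\gamma h>0$ on $[-1,1]$.

(e) $T_01=2\pi/15$.

*Proof.* Write points of $\mathbb S^4$ as $\omega=(\omega',\omega_5)$, and let $Y(\omega)=(\sqrt{w(\omega_5)}\,\omega',\omega_5)$. In polar coordinates one finds
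$$G_\gamma h(\omega_5)=\frac1{2\pi}\int_{\mathbb S^4}\frac{(c_h(\omega_5)-c_h(\xi_5))\,w(\xi_5)}{|Y(\omega)-Y(\xi)|^3}\,d\xi.\tag{13}$$
We first show that if $w\ge w_0$ and $u''\ge-M$, then
$$|\omega-\xi|\le C(w_0,M)\,|Y(\omega)-Y(\xi)|.\tag{14}$$

Write $\omega=(pe,z)$ and $\xi=(qe',t)$, with unit vectors $e,e'$ and $p=\sqrt{1-z^2}$, $q=\sqrt{1-t^2}$. Then
$$|\omega-\xi|^2=(z-t)^2+(p-q)^2+pq|e-e'|^2.$$
The same formula with $f(z),f(t)$ in place of $p,q$ gives $|Y(\omega)-Y(\xi)|^2$. Since $f(z)f(t)\ge w_0pq$, it remains to control $|p-q|\le2|z-t|/(p+q)$.

The bound on $u''$ gives $w\le M/2$. Since $u'(1)\le-2w_0$, it also gives $u'\le-w_0$ on $[1-w_0/M,1]$. If $z$ and $t$ both lie in this interval, or both in its mirror image, then
$$|f(z)-f(t)|\ge \frac{w_0|z-t|}{\sqrt{M/2}\,(p+q)}.$$
Otherwise $p+q\ge\sqrt{w_0/M}$ or $|z-t|\ge1\ge|p-q|$. This proves (14).

The singularity $|\omega-\xi|^{-3}$ is integrable on $\mathbb S^4$, so $G_\gamma h$ is a continuous odd function on $[-1,1]$. We can write
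$$T_\gamma h=\rho^3w^{-2}\,\mathcal A(w\,G_\gamma h),\qquad \mathcal Ag(z)=(1-z^2)^{-2}\int_z^1(1-t^2)g(t)\,dt.\tag{15}$$
The operator $\mathcal A$ is bounded from odd continuous functions to $X$, and $\mathcal Ag(1)=g(1)/4$.

(a) In a small complex neighbourhood of a point of $\mathcal O$, the functions $\sqrt w\in C^1$ and $\rho^3w^{-2}\in C^0$ depend holomorphically on $\gamma$. So does
$$|\omega-\xi|^{-2}\sum_i(Y_i(\omega)-Y_i(\xi))^2,$$
as a bounded continuous function on $\{\omega\neq\xi\}$. By (14) its real part is bounded below by a positive constant, so its power $-3/2$ is holomorphic too. Integration against $|\omega-\xi|^{-3}d\xi$ maps such functions boundedly into $C(\mathbb S^4)$. Now apply (13) and (15).

(b) The integrands in (13) are bounded by $C_j|\omega-\xi|^{-3}$ and are uniformly Lipschitz away from the diagonal. So the functions $G_\gamma h$ are bounded and equicontinuous. The functions $w$ and $\rho^3w^{-2}$ are uniformly Lipschitz. The claim follows from (15).

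(c) Here $u''\ge-2$ and $w\le1$, and Lemma 4(c) gives $|c|\le1$ and $\rho\le1$. Apply (13)–(15) with $M=2$.

(d) The function $c_h$ is nondecreasing and nonconstant. For $|z|<1$, write $\int_z^1uG_\gamma h$ as the double integral (7) with $c_h$ in place of $c$. This integral is positive. At $z=\pm1$, use $G_\gamma h(1)>0$ and (15).

(e) On $\mathbb S^2$ the kernel $|x-y|^{-1}$ has eigenvalue $4\pi/(2n+1)$ on spherical harmonics of degree $n$. Apply this to $y_1$ and $y_1y_3$ and use (8). This gives $G_01=(4\pi/3-4\pi/5)z$. Finally, $\mathcal Az=1/4$. ∎

Let $\lambda_*=15/(2\pi)$ and $B=\lambda_*T_0$. Then $B1=1$, and Lemma 6(d) has three consequences.

* The kernel of $\mathrm{Id}-B$ consists of the constants. Indeed, if $h=Bh$ were nonconstant, then $\max h-h=B(\max h-h)$ would be positive everywhere.
* The function $1$ is not in the range of $\mathrm{Id}-B$, because $h-Bh\le0$ at a minimum of $h$.
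* If $h=\lambda T_0h$ with $h\ge0$ and $h\not\equiv0$, then $\lambda=\lambda_*$. Indeed $\lambda>0$ and $h>0$, and we evaluate the equation at a maximum and at a minimum of $h$.

### The branch

We use the following result of Dancer and Buffoni–Toland [BT, Theorem 9.1.1], with the exhaustion formulated as in [CSV, Theorem 6].

> Let $\mathcal F:\mathbb R\times\mathcal O\to X$ be real-analytic with $\mathcal F(\lambda,0)=0$. Suppose that $D_\gamma\mathcal F$ is Fredholm of index zero at every zero of $\mathcal F$. Suppose that $\mathbb R\times\mathcal O$ is a union of closed bounded sets $Q_j$, each meeting $\mathcal F^{-1}(0)$ in a compact set. Suppose that $\ker D_\gamma\mathcal F(\lambda_*,0)=\mathbb R\gamma_*$ and $D_\lambda D_\gamma\mathcal F(\lambda_*,0)\gamma_*\notin\operatorname{ran}D_\gamma\mathcal F(\lambda_*,0)$.
>
> Then the zeros with $\gamma\ne0$ near $(\lambda_*,0)$ form the Crandall–Rabinowitz curve $(\lambda(s),\gamma(s))$, with $\gamma(s)=s\gamma_*+o(s)$. If $\lambda(s)$ is nonconstant, the half $s\ge0$ extends to a continuous curve of zeros on $[0,\infty)$ with these properties.
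>
> (α) It locally has an analytic reparametrization, and $D_\gamma\mathcal F$ is invertible along it except on a set of parameters without accumulation points.
>
> (β) Either it is periodic, or for each $j$ it lies outside $Q_j$ for all large $s$.
>
> (γ) If it passes at $s_1<s_2$ through the same point, and $D_\gamma\mathcal F$ is invertible there, then $s_2-s_1$ is a period.

We take
$$Q_j=\{|\lambda|\le j,\ \|\gamma\|\le j,\ w\ge1/j\},\qquad \gamma_*=1.$$
Lemma 6(a),(b) give analyticity and compactness. They also give the Fredholm property, since the derivative of a compact map is compact. The kernel and transversality conditions were checked above. Let $\Omega_s$ be the drop of $\gamma(s)$, dilated by $L_s=\lambda(s)^{1/3}$.

We next identify the local curve with Frank's. As $s\downarrow0$, the surface $\partial\Omega_s$ tends in $C^2$ to the sphere of radius $R_*=\lambda_*^{1/3}$, which encloses volume 10. By (1) and Schauder estimates the convergence holds in $C^{2,\alpha}$. The function $R\mapsto2/R+4\pi R^2/3$ has nonzero derivative at $R_*$, so the multiplier of $\Omega_s$ equals that of a ball of radius close to $R_*$.

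The uniqueness statement in the main theorem of [F] now places $\Omega_s$ on Frank's branch, with some small parameter $t\ne0$. The expansions in [F] give
$$L_s-f_s(0)=\tfrac32t+O(t^2),\qquad L_s=R_*+\tfrac67t+O(t^2).$$
Since $\gamma(s)>0$, we have $f_s(0)<L_s$, so $t>0$. Thus our curve begins with the prolate half of Frank's branch, and $\lambda(s)$ is nonconstant. The global theorem therefore applies.

**Proposition 7.** For all $s>0$ we have $\lambda(s)>0$ and $\min\gamma(s)>0$. The curve eventually leaves every $Q_j$.

*Proof.* We follow the cone argument of [BT, §9.2]. Suppose $s_0>0$ is the first parameter with $\min\gamma(s_0)=0$. By Lemma 6(d), $\lambda>0$ on $(0,s_0)$ and $\gamma(s_0)\equiv0$.

As $s\uparrow s_0$, the functions $h_s=\gamma(s)/\|\gamma(s)\|$ satisfy $h_s=\lambda(s)T_{\gamma(s)}h_s$. By Lemma 6(b), a subsequence converges to some $h\ge0$ of norm one with $h=\lambda(s_0)T_0h$. Hence $\lambda(s_0)=\lambda_*$.

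Choose $s_2<s_0$ close to $s_0$ at which $D_\gamma\mathcal F$ is invertible. By local uniqueness and positivity, this point of the curve is also attained at a small parameter $s_1\in(0,s_2)$. Property (γ) gives $\gamma(s_2-s_1)=0$, contradicting the choice of $s_0$.

So $\min\gamma(s)>0$ for all $s>0$, and then $\lambda(s)>0$. In particular the curve is not periodic, and (β) applies. ∎

Part 1 of Theorem 2 follows from (5) and Lemma 4(c).

## 5. The end of the branch

We return to the original scale. Let $\Omega$ be a regular equilibrium drop with $c'>0$, so that $P=I$. Write
$$V=|\Omega|,\qquad a=a(\Omega),\qquad R=\max f=f(z_1),\qquad b=\rho(L)=L-c(L).$$
By Lemma 4(c), $\Omega$ contains the ball $B(z_1e_3,R)$ and the two tip balls $B(\pm(L-b)e_3,b)$. In particular $b\le R\le L$, $R^3\le V$, and
$$u(L-t)\ge bt\qquad(0\le t\le b).\tag{16}$$

**Lemma 8.** We have $R\le C$. Moreover, at least one of the following holds: $L\le2b$, or $a\le2b$, or $b\ge1/C$.

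*Proof.* On $[z_1-R/2,z_1+R/2]$ we have $R/2\le f\le R$. Let $\Gamma$ be the middle half of this interval. For $z\in\Gamma$, restrict $t_1$ and $t_2$ in (7) to the two outer quarters, where $K\ge R^{-3}/C$. This gives
$$Rc'(z)\ge P(z)=I(z)\ge C^{-1}R^3\int_\Gamma c'.$$
Integrating over $\Gamma$ yields $R^3\le C$.

Now suppose $L>2b$ and $a>2b$. Define $z_b>0$ by $c(z_b)=L-2b$. Since $|\rho'|\le c'$, we have $f\le\rho\le2b$ on $[z_b,L]$. If $f'(z)>0$ at a point of this interval, then by evenness $f$ has a neck in $(-z,z)$ of radius less than $2b$. So $f$ is nonincreasing on $[z_b,L]$. In particular $z_b\ge c(z_b)=L-2b$.

Let $z=L-t\in[z_b,L)$, so that $t\le2b$. By (16) and monotonicity, $u(z)\ge bt/2\ge t^2/4$. The meridian from the pole to height $z$ therefore has length at most $f+t\le3f$. By (2) and $R\le C$, we get $P=I\le Cf^3$. Hence
$$c'(z)=\frac{\rho^3P}{f^4}\le\frac{Cb^3}{\sqrt{bt}}.$$
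Integration gives $b=c(L)-c(z_b)\le Cb^3$, so $b\ge1/C$. ∎

### Proof of Theorem 2, part 2

Fix $\beta\in(0,1)$. By Proposition 7, it suffices to show that all such drops with $a\ge\beta V^{1/3}$ lie, after normalization, in a single $Q_j$. Constants may now depend on $\beta$.

Let $d=\min(a,b)$. We have $a\ge\beta R$, so each alternative in Lemma 8 gives $d\ge R/C$. The minimum of $f$ on $[-(L-b),L-b]$ is attained at an endpoint or at a neck. Together with (16), this gives
$$u(z)\ge d\min(L-|z|,d).\tag{17}$$

We claim that $L\le Cd$.

*If there is a neck,* then $a\le R$. So (17) gives $\pi d^2L\le V\le\beta^{-3}R^3$, and the claim follows.

*If there is no neck,* then $d=b$ and $f$ is maximal at $0$. By Lemma 8 we may assume $b\ge1/C$. Since $k(0)\ge0$, we have $P(0)\le R$, and (3) gives $F(0)\le C$. On the other hand, $\Omega$ contains the cylinder $\{r<b,\ |z|<L-b\}$, and $b\le C$. So if $L-b>1$, then
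$$F(0)\ge C^{-1}\int_1^{L-b}\!\!\int_1^{L-b}\frac{dt_1\,dt_2}{(t_1+t_2)^2}.$$
The right side diverges as $L\to\infty$. Hence $L$ is bounded, and the claim follows.

After normalization we now have $\lambda=L^3\le C$. By (17), $w\ge d^2/(2L^2)\ge1/C$. Lemma 6(c) then bounds $\|\gamma\|$. ∎

### Proof of Theorem 2, part 3

Assume $|\Omega_s|\le V_0$ for all $s$.

**Step 1: $R\to0$ as $s\to\infty$.** Suppose $R\ge R_0>0$ along a sequence $s_n\to\infty$. Constants in this step may depend on $V_0$ and $R_0$.

By (2), $U\le C$. At $z_1$ we have $0\le k\le m=1/R$. Thus $0<\mu\le C$ and $|H|\le C$. In particular $b=2/H(L)\ge1/C$.

To bound $L$, observe that
$$\int_{\partial\Omega}m\,dS=4\pi L,\qquad \int_{\partial\Omega}k\,dS=2\pi\int r\theta_\tau\,d\tau=2\pi\int(\tfrac\pi2-\theta)\cos\theta\,d\tau\ge0 .$$
Multiplying (1) by $x\cdot\nu$ and integrating gives the virial identity $3\mu V=2\operatorname{Per}\Omega+5D(\Omega)$; see [F, §2]. Therefore
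$$4\pi L\le\int_{\partial\Omega}H\,dS\le\mu\operatorname{Per}\Omega\le\tfrac32\mu^2V\le C .$$

At a neck $z_0$ we have $c(z_0)=z_0$, so $|z_0|\le L-b$. The outer halves of the two tip balls lie on opposite sides of this neck. Hence $F(z_0)\ge1/C$. But (3) and $P=2f-f^2H$ give $F(z_0)\le Cf(z_0)$. So $a\ge1/C$ along the sequence, contradicting part 2.

**Step 2: convergence to a chain.** Dilate by $1/R$. The new drop has $\max f=1$ and volume at most $V_0/\lambda$, and it solves $(1_\lambda)$ with $\lambda=R^3\to0$. By (2),
$$\lambda\sup U\le C\lambda\log(2+V_0/\lambda)\to0,\qquad |H_\tau|\le C\lambda .$$
So the oscillation of $H$ tends to zero, and $P=\lambda I\to0$ uniformly by (3). At the maximum of $f$ we have $P=2-H$. Hence $H\to2$ uniformly.

Put $A=\sqrt{1-PH}=1+o(1)$. By (4), there is a continuous angle $\varphi$ along the meridian, vanishing at the north pole, with $\cos\theta=A\cos\varphi$ and $rk=A\sin\varphi$. From $rk=rH-\sin\theta$ we obtain
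$$(\cos\theta)_\tau=-\frac{rk}{\rho},\qquad (rk)_\tau=\frac{\cos\theta}{\rho}+rH_\tau .$$
Since $r\le\rho\le1$, it follows that
$$\varphi_\tau=\frac1\rho+\frac{rH_\tau\cos\theta}{A^2}=\frac{1+o(1)}\rho .$$
Thus $\varphi$ parametrizes the meridian, and uniformly along it
$$r=\frac{\sin\theta+A\sin\varphi}H=\sin_+\varphi+o(1),\qquad z_\varphi=-(1+o(1))\,r .$$

At the equator $\cos\theta=0$, so $\varphi=(N-\frac12)\pi$ there for an integer $N\ge1$. By symmetry, $\varphi=(2N-1)\pi$ at the south pole.

For large $s$, the vector $(\cos\theta,rk)$ is nonzero and depends continuously on $(s,z/L)$, by (5). So $N$ is eventually independent of $s$. By Lemma 5, $\Omega_s$ is an $(N,o(1))$-chain and
$$|\Omega_s|=R^3\big(4\pi N/3+o(1)\big)\to0.$$
Part 2 provides a neck, so $N\ge2$. ∎

**Remark (neck radii).** Let $V\to0$ with $N$ fixed, in either theorem. The $j$-th neck has radius $a_j=o(\ell)$, and $H=O(1/\ell)$. Hence $P=2a_j(1+o(1))$ there. By (3) and Newton's theorem for the limiting balls,
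$$a_j=(1+o(1))\,\frac{2\pi}9\,\ell^4\sum_{1\le i\le j<i'\le N}\frac1{(i'-i)^2}.$$
For $N=2$ this agrees with the asymptotics in [PFM].
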